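\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\vvert}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
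\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Set-up}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The anticanonical Iitaka inequality]{The anticanonical Iitaka inequality in positive characteristic, with the optimal threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\colon X\to Y$ be a fibration of smooth projective varieties in characteristic $p>0$. We prove that $\kappa(X,-K_X)\leq\kappa(X_y,-K_{X_y})+\kappa(Y,-K_Y)$ as soon as $|-K_X|_{\bQ}$ has log canonical threshold greater than one on a single smooth fibre. The bound is optimal. We assume nothing about Frobenius splittings, the base locus or resolution of singularities. We also treat pairs, and we show that semiampleness of the anticanonical divisor descends along smooth fibrations.
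\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Iitaka dimensions of $K_X$ and $-K_X$ give a first rough classification of projective varieties, and one wants to know how they behave in a fibration $f\colon X\to Y$ with general fibre $X_y$. Iitaka's conjecture $C_{n,m}$ bounds $\kappa(X,K_X)$ from below by $\kappa(X_y,K_{X_y})+\kappa(Y,K_Y)$. For the anticanonical divisor one expects an upper bound:
\begin{equation}\label{e-main}
\kappa(X,-K_X)\leq\kappa(X_y,-K_{X_y})+\kappa(Y,-K_Y).\tag{$C^-_{n,m}$}
\end{equation}
This fails already for ruled surfaces, so a hypothesis is needed. Building on work of Ejiri and Gongyo \cite{EG}, Chang \cite{Chang} proved \eqref{e-main} over $\bC$ when the stable base locus $\bB(-K_X)$ does not dominate $Y$. Benozzo, Brivio and Chang then showed that only the singularities of the base locus matter. For a smooth fibre $X_y$, let $\mathfrak b_m$ be the restriction to $X_y$ of the base ideal of $|-mK_X|$, and put
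\[
\lct(X_y;\vvert{-K_X}_y)\coloneqq\sup_{m\geq1}\ m\cdot\lct(X_y;\mathfrak b_m)\in[0,\infty].
\]
Over $\bC$ this number exceeds one exactly when the asymptotic multiplier ideal of the $\mathfrak b_m$ is trivial.

\begin{theorem}[{\cite[Theorem 1.4]{BBC}}]\label{t-BBC0}
A fibration of smooth complex projective varieties satisfies \eqref{e-main} if $\lct(X_y;\vvert{-K_X}_y)>1$ for general $y$.
\end{theorem}

Their main result is a counterpart in positive characteristic, with much stronger hypotheses.

\begin{theorem}[{\cite[Theorem 1.3]{BBC}}]\label{t-BBCp}
A generically smooth fibration of smooth projective varieties in characteristic $p>0$ satisfies \eqref{e-main} if $Q^0_y(X,0)=k(y)$ for general $y$ and the base locus of $|-mK_X|$ does not dominate $Y$ for some $m$ prime to $p$.
\end{theorem}

The condition on $Q^0_y$, recalled in Remark~\ref{r-Q0}, forces $X_y$ to be globally $F$-split. It therefore excludes fibres as simple as supersingular elliptic curves. We show that the hypothesis of Theorem~\ref{t-BBC0} is enough in every characteristic, and that it need only be checked on one fibre.

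\begin{theorem}[see Theorem~\ref{t-main}]\label{t-intro}
Let $f\colon X\to Y$ be a fibration of smooth projective varieties over an algebraically closed field of characteristic $p>0$. Suppose that there is a point $y_0\in Y$ such that $f$ is smooth along $X_{y_0}$ and
\[
\lct(X_{y_0};\vvert{-K_X}_{y_0})>1.
\]
Then, for general $y\in Y$,
\[
\kappa(X,-K_X)\leq\kappa(X_y,-K_{X_y})+\kappa(Y,-K_Y).
\]
Equality holds if $\kappa(Y,-K_Y)=0$ and $\bB(-K_X)$ does not dominate $Y$. Moreover, there are $l\geq1$ and a neighbourhood $U$ of $y_0$ such that
\begin{enumerate}
\item[(a)] $|-lK_Y|$ has no base point in $U$;
\item[(b)] if $y,y'\in U$ have the same image under $\phi_{|-lK_Y|}$, then $X_y\cong X_{y'}$.
\end{enumerate}
\end{theorem}

By (b), the general fibres depend on at most $\kappa(Y,-K_Y)$ parameters. Part (a) has the following consequence.

\begin{corollary}\label{c-semiample}
Let $f\colon X\to Y$ be a smooth fibration of smooth projective varieties in characteristic $p>0$. If $-K_X$ is semiample, then so is $-K_Y$.
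\end{corollary}

Fujino and Gongyo asked for this in arbitrary characteristic \cite[5.1]{FG}, and Birkar and Chen proved it in characteristic zero \cite{BC}. Ejiri \cite{Ejiri} obtained positive characteristic versions of the other known descent results for $-K_X$, but not of this one.

Theorem~\ref{t-main} is stated for pairs on normal varieties, with arbitrary rational coefficients. There we require one fibre to be \emph{uniformly klt}, which means that it stays log canonical under small perturbations of the boundary. This is the same as klt when a log resolution exists. We do not prove that the two notions agree in general, and for smooth fibres no such statement is needed. A second result, Theorem~\ref{t-Fpure}, covers $F$-pure fibres which need not be klt. It contains the version of Theorem~\ref{t-BBCp} for pairs, \cite[Theorem 7.2]{BBC}, and again the base locus may dominate $Y$.

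Before \cite{BBC}, Benozzo \cite{Benozzo} had proved \eqref{e-main} in positive characteristic over curves, and for threefolds when $p\geq5$. She assumed smooth general fibres and the base locus condition of Theorem~\ref{t-BBCp}. She also found counterexamples with non-normal fibres, so some hypothesis on the singularities of the fibres is necessary.

\subsection{Proof idea}

The strict inequality in Theorem~\ref{t-intro} cannot be relaxed.

\begin{example}[{compare \cite[Example 1.7]{Chang}}]\label{e-sharp}
Let $Y$ be an elliptic curve, let $N$ be an ample divisor on $Y$, and let $X=\bP(\cO_Y\oplus\cO_Y(-N))$, with negative section $C$. Then $-K_X\sim C+(C+f^*N)$, where $C+f^*N$ is big, semiample and of degree zero on $C$. So for sufficiently divisible $m$ the series $|-mK_X|$ is the sum of $mC$ and a free series. The threshold equals $1$ on every fibre, and \eqref{e-main} would read $2\leq1+0$.
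\end{example}

In \cite{Chang,BBC}, sections on $Y$ come from a canonical bundle formula. In characteristic $p$ the formula used is that of Das and Schwede \cite{DS}, which needs globally $F$-split fibres. We obtain sections from invariant theory instead.

\begin{itemize}
\item[\textbf{(1)}] \textbf{Invariants give sections.} Fix a polarisation. The section ring $R$ of a fibre carries multilinear operations, made from products, Jacobians, Frobenius traces and the sections of $-mK_X$. Finitely many of them define a point in a representation of a product of general linear groups. A homogeneous invariant of this representation gives a section of a multiple of $-K_Y$.

\item[\textbf{(2)}] \textbf{Gap theorem.} Suppose that a subalgebra of $R$ is closed under the operations and has almost full volume. Then it contains a fixed non-zero ideal. Otherwise we construct a real valuation with small log discrepancy and approximate it by divisors, which contradicts the hypothesis on the fibre.

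\item[\textbf{(3)}] \textbf{Separation theorem.} By Step (2), a one-parameter degeneration of the operations leaves almost all of $R$ unchanged. It follows that the invariants determine the fibre together with the restriction of $\phi_{|-mK_X|}$.

\item[\textbf{(4)}] \textbf{Counting dimensions.} The image of $X_y$ under $\phi_{|-mK_X|}$ thus depends on at most $\kappa(Y,-K_Y)$ parameters, which gives \eqref{e-main}.
\end{itemize}

Deriving positivity from invariants of the multiplication maps of a family is a classical idea, see \cite{CH,Viehweg}. The valuation in Step (2) is produced by a variant of Berkovich's proof that the spectrum of a Banach ring is non-empty \cite[Theorem 1.2.1]{Berkovich}. Its log discrepancy is the one defined by Canton \cite{Canton}.

\section{Preliminaries}

\subsection{Conventions and notation}

\begin{itemize}
\item We work over an algebraically closed field $k$ of characteristic $p>0$, and $q$ always stands for $p^e$. Varieties are integral and points are closed.
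\item A \emph{fibration} is a projective morphism $f\colon X\to Y$ with $f_*\cO_X=\cO_Y$. From now on $n$ is its relative dimension. We assume $n\geq1$, since for birational $f$ our results follow by pushing sections forward.
\item We write $\phi_{|L|}$ for the rational map given by a Weil divisor $L$ on a normal projective variety. For a $\bQ$-divisor $L$, $\kappa(X,L)$ is the largest dimension of the image of a map $\phi_{|mL|}$, or $-\infty$ if all $|mL|$ are empty.
\item Valuations are real-valued and trivial on $k$. A valuation is \emph{divisorial} if it is a positive multiple of $\ord_E$ for a prime divisor $E$ on a normal model. We write $A_{V,\Delta}(E)$ for the log discrepancy of a pair.
\end{itemize}

\subsection{Anticanonical systems}

Let $V$ be a normal projective variety of dimension $n$. An \emph{anticanonical system of index $m$} is a finite family $s=(s_i)$ of elements of $H^0(V,-mK_V)$, not all zero. Each $s_i$ is also a rational section of $-mK_{V'}$ on every normal model $V'$. So for a prime divisor $E$ over $V$ we can put
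\[
a_s(E)\coloneqq1-\frac1m\min_i\ord_E(s_i).
\]
Suppose that $\Delta\geq0$, that $m(K_V+\Delta)$ is Cartier, and that the $s_i$ come from sections of $-m(K_V+\Delta)$ with base ideal $\mathfrak b$. Then
\begin{equation}\label{e-as}
a_s(E)=A_{V,\Delta}(E)-\frac1m\ord_E(\mathfrak b).
\end{equation}

\begin{definition}
The system $s$ is \emph{klt} if $a_s(E)>0$ for all $E$. It is \emph{uniformly klt} if for every effective Cartier divisor $\Gamma$ on $V$ there is $\epsilon>0$ such that $a_s(E)\geq\epsilon\ord_E(\Gamma)$ for all $E$.
\end{definition}

\begin{lemma}\label{l-criteria}
In the situation of \eqref{e-as}, $s$ is uniformly klt in each of the following cases:
\begin{enumerate}
\item[(i)] $(V,\Delta)$ is strongly $F$-regular, for instance $V$ is smooth and $\Delta=0$, and $m\cdot\lct(V,\Delta;\mathfrak b)>1$;
\item[(ii)] $s$ is klt and $(V,\Delta,\mathfrak b)$ has a log resolution.
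\end{enumerate}
\end{lemma}

\begin{proof}
In case (i) we have $a_s\geq cA_{V,\Delta}$ for some $c>0$. For small $\epsilon$ the pair $(V,\Delta+\epsilon\Gamma)$ is strongly $F$-regular \cite[Corollary 6.1]{SS}, hence klt \cite[Theorem 3.3]{HW}. So $A_{V,\Delta}(E)\geq\epsilon\ord_E(\Gamma)$.

In case (ii), $a_s=A_{V',\Delta'}$, where $V'$ is smooth and $\Delta'$ has simple normal crossings and coefficients less than one. Then $a_s\geq cA_{V',0}$ for some $c>0$, and we conclude as in (i).
\end{proof}

\begin{setup}\label{setup}
We are given
\begin{itemize}
\item a fibration $f\colon X\to Y$ of normal projective varieties whose general fibre is normal,
\item an effective $\bQ$-divisor $B$ on $X$ and a $\bQ$-Cartier $\bQ$-divisor $D$ on $Y$.
\end{itemize}
We put $L\coloneqq-K_X-B-f^*D$ and $M\coloneqq-K_Y-D$. Neither is assumed to be $\bQ$-Cartier. An integer $m$ is \emph{admissible} if $mB$ is integral and $mD$ is Cartier.

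Let $Y_1$ be the largest smooth open subset of $Y$ over which $f$ is flat. Its complement has codimension at least two. Let $Y^\circ\subseteq Y_1$ be the open set of points with normal fibre.
\end{setup}

Let $m$ be admissible. Since $B\geq0$, a section $\sigma\in H^0(X,mL)$ gives a section of $-mK_{X/Y}+f^*(mM)$ over $Y_1$. For $y\in Y^\circ$ we trivialise $\cO_Y(mM)$ at $y$, restrict to the smooth locus of $X_y$ and extend by normality. This yields
\[
\sigma_y\in H^0(X_y,-mK_{X_y}).
\]
Changing the trivialisation multiplies all the $\sigma_y$ by one scalar.

\begin{definition}
A point $y\in Y^\circ$ is \emph{$m$-good} if a basis of $H^0(X,mL)$ restricts to a uniformly klt system on $X_y$. It is \emph{good} if it is $m$-good for some admissible $m\geq1$.
\end{definition}

Taking powers of sections shows that an $m$-good point is $m'$-good for every positive multiple $m'$ of $m$.

Let $\kappa_f(L)$ be the maximum, over all admissible $m\geq1$, of the dimension of the image of a general fibre under $\phi_{|mL|}$. For general $y$ we have
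\begin{equation}\label{e-kappaf}
\kappa_f(L)\leq\kappa(X,L),\qquad\kappa_f(L)\leq\kappa(X_y,L_y).
\end{equation}
The second inequality is an equality if $L$ is $\bQ$-Cartier and $\bB(L)$ does not dominate $Y$, because a free subseries of $|mL_y|$ has image of dimension $\kappa(X_y,L_y)$.

\subsection{Traces of Frobenius}

Let $K=k(V)$ and $\omega_K=\Omega^n_{K/k}$. The trace of the $e$-th Frobenius is an additive map $\Tr^e\colon\omega_K^{1-q}\to K$ with $\Tr^e(h^q\,\cdot\,)=h\Tr^e(\,\cdot\,)$. For a Cartier divisor $H$ it maps $H^0(V,(1-q)K_V+qH)$ to $H^0(V,H)$. For $0\neq\theta\in\omega_K$ put $T_\theta(g)\coloneqq\Tr^1(g\theta^{1-p})$. Its $e$-th iterate is $T^e_\theta(g)=\Tr^e(g\theta^{1-q})$.

Let $t=(t_1,\dots,t_n)$ be a $p$-basis of $K$, that is, a separating transcendence basis. Put $\theta_t\coloneqq d\log t_1\wedge\dots\wedge d\log t_n$. Each $g\in K$ has a unique expansion
\begin{equation}\label{e-expansion}
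g=\sum_{I\in\{0,\dots,q-1\}^n}g_I^q\,t^I,\qquad\text{and}\qquad g_I=T^e_{\theta_t}(gt^{-I}).
\end{equation}

\subsection{Invariant theory}

We use the following facts, which hold in every characteristic. For (i) see \cite{Haboush} and \cite[Appendix to Chapter 1]{MFK}, and for (ii) see \cite[Theorem 1.4]{Kempf}.

\begin{theorem}\label{t-GIT}
Let $\bV$ be a finite-dimensional rational representation of a reductive group $G$.
\begin{enumerate}
\item[(i)] The ring $k[\bV]^G$ is finitely generated. Each orbit closure contains a unique closed orbit. Two points lead to the same closed orbit if and only if all invariants agree on them.
\item[(ii)] For each $\xi\in\bV$ there is a one-parameter subgroup $\zeta$ of $G$ such that $\lim_{t\to0}\zeta(t)\xi$ exists and has closed orbit.
\end{enumerate}
\end{theorem}

\section{Log discrepancies of valuations}

In this section $K$ is the function field of a variety of dimension $n$, and $0\neq\theta\in\omega_K$. For a valuation $v$ of $K$ put
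\[
A_\theta(v)\coloneqq\frac1{p-1}\sup\{v(g):T_\theta(g)=1\}\in\bR\cup\{\infty\}.
\]
For divisors this formula is due to Cascini, Musta\c{t}\u{a} and Schwede. Canton \cite{Canton} used it to define log discrepancies of arbitrary valuations, and compared them with divisorial ones assuming log resolutions. Temkin's K\"ahler seminorms \cite{Temkin} are closely related. We need a comparison which does not use resolutions, so we give full proofs.

\begin{lemma}\label{l-basic}
Let $v$ be a valuation of $K$.
\begin{enumerate}
\item[(i)] $(q-1)A_\theta(v)=\sup\{v(g)-qv(T^e_\theta g):T^e_\theta g\neq0\}$ for all $e\geq1$.
\item[(ii)] $A_{h\theta}(v)=A_\theta(v)+v(h)$ for all $h\in K^*$.
\item[(iii)] If $t$ is a $p$-basis, then $A_{\theta_t}(v)\geq0$, and in \eqref{e-expansion} we have $v(g_I^qt^I)\geq v(g)-(q-1)A_{\theta_t}(v)$.
\item[(iv)] $A_\theta(\ord_E)=1+\ord_E(\theta)$ for every prime divisor $E$.
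\end{enumerate}
\end{lemma}

\begin{proof}
For $e=1$, (i) follows on dividing $g$ by $(T_\theta g)^p$. Iterating the resulting inequality gives ``$\geq$'' for all $e$. Conversely, $T_\theta g=1$ implies $T^e_\theta(g^{(q-1)/(p-1)})=1$.

Part (ii) follows from $T_{h\theta}(g)=T_\theta(gh^{1-p})$. Part (iii) follows from $T_{\theta_t}(1)=1$, (i) and \eqref{e-expansion}.

For (iv), let $t_1$ be a uniformiser at $E$ and let $t_2,\dots,t_n$ lift a $p$-basis of $k(E)$. Then $\ord_E(\sum g_I^pt^I)=\min_I\ord_E(g_I^pt^I)$, so $A_{\theta_t}(\ord_E)=0$. As $\theta_t$ has a simple pole along $E$, we conclude by (ii).
\end{proof}

The last assertion of the next lemma should be compared with \cite{DSm}.

\begin{lemma}\label{l-basis}
Suppose that $A_\theta(v)<\infty$. Then for every $\epsilon>0$ there is a $p$-basis $t$ with $A_{\theta_t}(v)\leq\epsilon$. If moreover the value group of $v$ is infinite cyclic, then $v$ is divisorial.
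\end{lemma}

\begin{proof}
Write $|\cdot|=\exp(-v)$ and $\rho=\exp(-\epsilon/n)$. Every $K^p$-linear map $K\to K^p$ has the form $g\mapsto T_\theta(hg)^p$, so it is continuous. Hence every $K^p$-subspace of $K$ is closed. We can therefore build a tower $K^p=K_0\subset\dots\subset K_n=K$ with $K_i=K_{i-1}(t_i)$, $t_i\notin K_{i-1}$ and
\[
|t_i-c|\geq\rho|t_i|\quad\text{for all }c\in K_{i-1}.
\]
The same inequality holds for $c$ in the completion $\widehat K_{i-1}$.

Let $\beta$, in an algebraic closure of $\widehat K$, have degree less than $p$ over $\widehat K_{i-1}$. Since $t_i^p\in K_{i-1}$, all conjugates of $\beta$ are at the same distance from $t_i$. Their mean lies in $\widehat K_{i-1}$, so $|t_i-\beta|\geq\rho|t_i|$. It follows that $|t_i-\beta|\geq\rho\max(|t_i|,|\beta|)$. Factoring a polynomial of degree less than $p$ and using multiplicativity of the Gauss norm, we get
\[
\Big|\sum_{j<p}c_jt_i^j\Big|\geq\rho^{p-1}\max_j|c_jt_i^j|\qquad(c_j\in K_{i-1}).
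\]
Going down the tower gives $|g|\geq\rho^{n(p-1)}|T_{\theta_t}g|^p$ for all $g$. That is, $A_{\theta_t}(v)\leq\epsilon$.

Now rescale $v$ to have value group $\bZ$ and take $\epsilon<1/(p-1)$. By Lemma~\ref{l-basic}(iii), $v(\sum g_I^pt^I)=\min_Iv(g_I^pt^I)$. At least $p^{n-1}$ of the monomials $t^I$ have value divisible by $p$. After multiplication by $p$-th powers they become units whose classes in the residue field $k_v$ are linearly independent over $k_v^p$. So $k_v$ has transcendence degree at least $n-1$ over $k$, and $v$ is divisorial by Zariski's lemma \cite[Lemma 2.45]{KM}.
\end{proof}

\begin{proposition}\label{p-approx}
Let $v$ be a non-trivial valuation with $A_\theta(v)<\infty$, let $\Sigma\subset K^*$ be finite and let $\eta>0$. Then there is a divisorial valuation $w$ such that $A_\theta(w)<A_\theta(v)+\eta$ and $|w(g)-v(g)|<\eta$ for all $g\in\Sigma$.
\end{proposition}

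\begin{proof}
\emph{Step 1.} We first show that, on any finite set $\{h_i\}\subset K^*$, $v$ can be approximated by a rational multiple of some $\ord_E$. Pick $h$ with $v(h)>0$, a large integer $N$, and integers $a_i$ such that $h_i^Nh^{-a_i}$ and $h_i^{-N}h^{a_i+2}$ have positive value. Take an affine model on which $v$ has a centre and on which $h$ and these elements are regular. They all have positive order along any divisor $E$ over this centre. So $\ord_E(h_i)/\ord_E(h)$ is within $2/N$ of $v(h_i)/v(h)$, and it remains to rescale $\ord_E$.

\emph{Step 2.} Fix a small rational $\epsilon>0$ and a $p$-basis $t$ with $A_{\theta_t}(v)\leq\epsilon$. Enlarge $\Sigma$ so that it contains $\theta/\theta_t$ and generates the field $K$. Let
\[
\tau\colon K\to K[[z_1,\dots,z_n]],\qquad\tau(g)=\sum_I\partial_I(g)z^I,
\]
be the $k$-algebra homomorphism with $\tau(t_i)=t_i(1+z_i)$ and $\partial_0=\mathrm{id}$. If all entries of $I$ are less than $q$, then $\partial_I$ is $K^q$-linear and multiplies each monomial in $t$ by an integer. For $I\neq0$ we can take $q\leq p|I|$. So Lemma~\ref{l-basic}(iii) gives
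\begin{equation}\label{e-taylor}
v(\partial_Ig)\geq v(g)-p\epsilon|I|\qquad\text{for all }g\in K.
\end{equation}
For a valuation $u$ of $K$ put $\widehat u(\sum c_Iz^I)\coloneqq\inf_I\,(u(c_I)+2p\epsilon|I|)$. We claim that
\begin{equation}\label{e-claim}
\widehat u(\tau g)=u(g)\qquad\text{for all }g\in\Sigma,
\end{equation}
provided $u$ is close enough to $v$ on a suitable finite subset of $K^*$.

Fix $g\in\Sigma$. Choose a polynomial $Q(t,x)$ over $k$ with $Q(t,g)=0$ and $g'\coloneqq(\partial Q/\partial x)(t,g)\neq0$. Let $\gamma$ be the truncation of $\tau g$ in degree $N$, and write $Q(\tau t,\gamma+x)=\sum_jc_jx^j$ with $c_j\in K[z]$. By \eqref{e-taylor}, the numbers $\widehat v(c_j)$ are bounded below independently of $N$, while $\widehat v(c_0)$ and $\widehat v(c_1-\tau g')$ tend to infinity with $N$. So we can choose first a large real number $\lambda$, and then $N$, such that the following inequalities hold for $u=v$:
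\begin{gather*}
\lambda>u(g),\qquad\widehat u(\gamma-g)>u(g),\qquad\widehat u(c_0)>u(g')+\lambda,\\
\widehat u(c_1-g')>u(g'),\qquad\widehat u(c_j)+(j-1)\lambda>u(g')\quad(j\geq2).
\end{gather*}
They are strict and involve finitely many elements of $K$, so they persist for $u$ close to $v$. The map
\[
x\mapsto x-Q(\tau t,\gamma+x)/g'
\]
is a $z$-adic contraction of the maximal ideal of $K[[z]]$, with fixed point $\tau g-\gamma$. By our inequalities it preserves the $z$-adically closed set $\{\widehat u\geq\lambda\}$. Hence $\widehat u(\tau g-\gamma)\geq\lambda$, and \eqref{e-claim} follows.

\emph{Step 3.} By Step 1 we can take $u$ to be a rational multiple of some $\ord_E$. Then $\widehat u$ takes values in a discrete group. By Gauss's lemma it is a valuation on the ring of series with $\widehat u>-\infty$, and so on its fraction field. This field contains $\tau(K)$. Thus $w\coloneqq\widehat u\circ\tau$ is a discrete valuation of $K$ which agrees with $u$ on $\Sigma$. It is non-trivial, as we may assume that $v$ does not vanish on all of $\Sigma$.

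Under $\tau$, the derivation $\delta_i=t_i\,\partial/\partial t_i$ corresponds to $(1+z_i)\,\partial/\partial z_i$, which lowers $\widehat u$ by at most $2p\epsilon$. By \eqref{e-expansion},
\[
(T_{\theta_t}g)^p=\prod_{i=1}^n(1-\delta_i^{p-1})\,g.
\]
So $A_{\theta_t}(w)\leq2np\epsilon$, and $w$ is divisorial by Lemma~\ref{l-basis}. Finally, Lemma~\ref{l-basic} gives $A_\theta(w)\leq2np\epsilon+u(\theta/\theta_t)$ and $v(\theta/\theta_t)\leq A_\theta(v)$. We conclude by taking $\epsilon$ small and $u$ close to $v$.
\end{proof}

For an anticanonical system $s$ of index $m$ we now put
\[
a_s(v)\coloneqq A_\theta(v)-\frac1m\min_iv(s_i\theta^m).
\]
By Lemma~\ref{l-basic} this does not depend on $\theta$, and $a_s(c\ord_E)=c\,a_s(E)$ for $c>0$.

\section{Gap theorem}\label{s-gap}

In this section $V$ is a normal projective variety of dimension $n\geq1$, and $s$ is an anticanonical system of index $m$. We fix a very ample divisor $H$ such that $R=\bigoplus_{d\geq0}H^0(V,dH)$ is generated by $R_1$. We put $r_d=\dim R_d$, and we write $\cK=\bigoplus_{d\in\bZ}\cK_d$ for the ring of rational sections of the multiples of $H$. Elements of graded rings are always taken to be homogeneous.

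\subsection{Operations on the section ring}

For $\mathbf g=(g_0,\dots,g_n)\in R_d^{n+1}$, the expression
\[
\Jac(\mathbf g)\coloneqq\sum_i(-1)^ig_i\,dg_0\wedge\dots\wedge\widehat{dg_i}\wedge\dots\wedge dg_n,
\]
computed in a local trivialisation, satisfies $\Jac(h\mathbf g)=h^{n+1}\Jac(\mathbf g)$. It therefore defines a section of $K_V+(n+1)dH$. For $e\geq1$ put
\[
j_e\coloneqq\lceil(q-1)/m\rceil,\qquad l_e\coloneqq mj_e-(q-1)\in\{0,\dots,m-1\}.
\]

\begin{definition}\label{d-op}
The \emph{operations} on $R$ are the following maps, whose inputs are elements of $R$ of prescribed positive degrees:
\begin{enumerate}
\item[(O1)] $(g,g')\mapsto gg'$;
\item[(O2)] $(\mathbf g_1,\dots,\mathbf g_m)\mapsto s_i\Jac(\mathbf g_1)\cdots\Jac(\mathbf g_m)$;
\item[(O3)] $(g,\mathbf g_1,\dots,\mathbf g_{l_e})\mapsto\Tr^e\big(g\,s_i^{j_e}\Jac(\mathbf g_1)\cdots\Jac(\mathbf g_{l_e})\big)$, where $e\geq1$ and $q$ divides the sum of the degrees of the inputs.
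\end{enumerate}
Their \emph{weights} are $0$, $1$ and $j_e$ respectively. For (O1) and (O2) we set $e=0$ and $q=1$. A family of subspaces $S_d\subseteq R_d$, $d\geq1$, is \emph{closed} if it is stable under all operations. In that case $S=k\oplus\bigoplus_dS_d$ is a subalgebra of $R$.
\end{definition}

In all three cases the output lies in $R$, and $q$ times its degree is the sum of the degrees of the inputs.

Choose a general $\mathbf x=(x_0,\dots,x_n)\in R_1^{n+1}$. Then $R$ is finite of degree $H^n$ over $k[x_0,\dots,x_n]$, and $J\coloneqq\Jac(\mathbf x)\neq0$. We may assume that $s_1\neq0$, and we put
\[
b\coloneqq s_1J^m\in R_{m(n+1)}\setminus\{0\}.
\]

\begin{theorem}[Gap theorem]\label{t-gap}
Assume that $s$ is uniformly klt. Then there are $\beta>0$ and $d_0$ with the following property. If $S$ is closed and, for some $d\geq d_0$,
\[
\dim R_d/S_d\leq\beta d^n\qquad\text{and}\qquad\dim R_{d+1}/S_{d+1}\leq\beta d^n,
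\]
then $bR\subseteq S$.
\end{theorem}

\subsection{Two lemmas on traces}

For each $i$ with $s_i\neq0$, each $e\geq1$ and $g\in\cK$ put
\[
\psi_{i,e}(g)\coloneqq\Tr^e(g\,s_i^{j_e}J^{l_e})
\]
if $q$ divides $\deg g+l_e(n+1)$, and $\psi_{i,e}(g)\coloneqq0$ otherwise. These maps preserve $R$ and satisfy $\psi_{i,e}(h^qg)=h\psi_{i,e}(g)$ for $h\in\cK$. The next lemma says that $b$ behaves like a test element. Put $C\coloneqq(m+1)(n+1)$.

\begin{lemma}\label{l-test}
Let $0\neq z\in R$ and let $e\geq1$ satisfy $q>H^n\deg z$. Then there is $z'\in R$ with $\deg(zz')\leq Cq$ and $\psi_{1,e}(zz')=b$.
\end{lemma}

\begin{proof}
The norm $\Nm(z)\in k[x_0,\dots,x_n]$ is non-zero, has degree less than $q$, and is divisible by $z$ in $R$. Let $cx^I$ be one of its terms and put $g=(x_0\cdots x_n)^{q-1}/(cx^I)\in R$. With $t_i=x_i/x_0$ we have $J=x_0\cdots x_n\theta_t$, so
\[
g\Nm(z)J^{1-q}=\frac{\Nm(z)}{cx^I}\,\theta_t^{1-q}.
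\]
The coefficient on the right is a Laurent polynomial in $t$ with constant term $1$ and with exponents less than $q$ in absolute value. Hence $\Tr^e(g\Nm(z)J^{1-q})=1$. Since $s_1^{j_e}J^{l_e}=b^{j_e}J^{1-q}$, we can take $z'=b^{q-j_e}g\Nm(z)/z$.
\end{proof}

Let $v$ be a valuation of $k(V)=\cK_0$. For $g\in\cK_d$ we put $v(g)\coloneqq v(g/x^d)$, where $x\in R_1$ does not vanish at the centre of $v$. Then $v\geq0$ on $R$. Let $\theta=J/x^{n+1}$. In the trivialisation given by $x$, the map $\psi_{i,e}$ is $g\mapsto T^e_\theta(g\,(s_i\theta^m)^{j_e})$. By Lemma~\ref{l-basic}(i),
\[
\sup_{\psi_{i,e}(g)\neq0}\big(v(g)-qv(\psi_{i,e}g)\big)=(q-1)A_\theta(v)-j_ev(s_i\theta^m).
\]
Consequently
\begin{equation}\label{e-aspsi}
a_s(v)=\max_i\,\lim_{e\to\infty}\,\frac1q\sup_{\psi_{i,e}(g)\neq0}\big(v(g)-qv(\psi_{i,e}g)\big).
\end{equation}

\begin{lemma}\label{l-alpha}
If $s$ is uniformly klt, there is $\alpha\in(0,1)$ such that $a_s(v)\geq\alpha\,v(h)/\deg h$ for all valuations $v$ and all non-zero $h\in R$ of positive degree.
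\end{lemma}

\begin{proof}
We may assume that $v$ is non-trivial and that $a_s(v)<\infty$. There is $\epsilon>0$ such that $a_s(w)\geq\epsilon w(b)$ for all divisorial $w$. The number $w(b)$ is the maximum of $w(b/x^{\deg b})$ as $x$ runs through a basis of $R_1$. So Proposition~\ref{p-approx} gives $a_s(v)\geq\epsilon v(b)$.

Apply Lemma~\ref{l-test} to $z=h^a$ with $a=\lfloor(q-1)/(H^n\deg h)\rfloor$. We have $v(zz')-qv(\psi_{1,e}(zz'))\geq av(h)-qv(b)$. Dividing by $q$ and using \eqref{e-aspsi}, we obtain
\[
\frac{v(h)}{H^n\deg h}\leq v(b)+a_s(v)\leq(1+\epsilon^{-1})\,a_s(v).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{t-gap}}

The number $r_d$ grows like a positive multiple of $d^n$. So we can choose $\beta>0$ and $d_0$ such that, for all $d\geq d_0$,
\begin{equation}\label{e-beta}
(1+r_1)\beta d^n<r_{d-\deg b}\qquad\text{and}\qquad\beta d^n<r_{\lceil\alpha d\rceil-1}.
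\end{equation}
Let $S$ and $d$ be as in the theorem. By the first inequality there is a non-zero $\varpi\in bR_{d-\deg b}$ with $\varpi\in S$ and $\varpi R_1\subseteq S$. Then $\varpi^aR_a\subseteq S$ for all $a$. For $g\in R[\varpi^{-1}]$ put
\[
\nu(g)\coloneqq\sup\{a\in\bZ:g\in\varpi^aS\},\qquad\mu_0(g)\coloneqq\lim_{j\to\infty}\nu(g^j)/j.
\]
The limit exists by superadditivity, and $\nu(g)\leq\mu_0(g)\leq(\deg g)/d$ for $g\neq0$. We also have $\nu(g)\geq-\deg g$ for $g\in R$. Since $\Jac(\varpi\mathbf x)=\varpi^{n+1}J$ and $l_e<m$, stability under (O3) gives
\begin{equation}\label{e-closed}
\nu(g)\geq m(n+1)\quad\Longrightarrow\quad\psi_{i,e}(g)\in S\ \text{ for all }i,e.
\end{equation}
In Steps 1--3 we show that $\mu_0\geq0$ on $R_1$. Step 4 deduces the theorem.

\smallskip
\emph{Step 1: gauges.} Put $C_1=C+d+1+m(n+1)$. Call a function $\mu$ on the homogeneous elements of $R[\varpi^{-1}]$, with values in $\bR\cup\{\infty\}$, a \emph{gauge} if
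\begin{itemize}
\item $\mu\geq\mu_0$ and $\mu(1)=0$;
\item $\mu(g+h)\geq\min(\mu(g),\mu(h))$ whenever $\deg g=\deg h$;
\item $\mu(gh)\geq\mu(g)+\mu(h)$, and $\mu(g^j)=j\mu(g)$ for $j\geq1$;
\end{itemize}
and if in addition
\begin{equation}\label{e-gauge}
\mu(g)>C_1\quad\Longrightarrow\quad\mu(\psi_{i,e}g)\geq0\ \text{ for all }i,e.
\end{equation}
A gauge satisfies $\mu(\varpi^{\pm1})\geq\pm1$, and hence $\mu(\varpi^ag)=a+\mu(g)$ for $a\in\bZ$.

We check that $\mu_0$ is a gauge. The three listed conditions are the usual properties of a spectral seminorm. For \eqref{e-gauge}, suppose first that $\mu_0(g)>C+d$. Write $\varpi=bh$ and apply Lemma~\ref{l-test} with $z=1$. Then $\varpi g=\psi_{1,e}(g^qh^qz')$, and
\[
\nu(g^qh^qz')\geq\nu(g^q)-(C+d)q\longrightarrow\infty\qquad(e\to\infty).
\]
So $\varpi g\in S$ by \eqref{e-closed}. If now $\mu_0(g)>C_1$, we apply this to $g\varpi^{-1-m(n+1)}$ and find that $\nu(g)\geq m(n+1)$. Then \eqref{e-closed} gives \eqref{e-gauge}.

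\smallskip
\emph{Step 2: localising a gauge.} Let $\mu$ be a gauge and let $\mu(h)<\infty$. The sequence $\mu(gh^j)-j\mu(h)$ is non-decreasing in $j$. Call its limit $\mu_h(g)$. Then
\[
\mu_h\geq\mu,\qquad\mu_h(hg)=\mu(h)+\mu_h(g),
\]
and $\mu_h$ inherits the three listed conditions. We show that it satisfies \eqref{e-gauge}.

Suppose that $\mu_h(g)>C_1$. Choose $\eta>0$ with $\mu(gh^j)-j\mu(h)>C_1+\eta$ for all large $j$. Fix $i$, $e$ and $\eta'\in(0,\eta/q)$. There are arbitrarily large $j$ with $|j\mu(h)-a|<\eta'$ for some $a\in\bZ$. For these, $\mu(g\,(h^j\varpi^{-a})^q)>C_1$, and so
\[
\mu(\psi_{i,e}(g)h^j)\geq a>j\mu(h)-\eta'.
\]
As $\eta'$ is arbitrarily small, $\mu_h(\psi_{i,e}g)\geq0$. Thus $\mu_h$ is a gauge.

\smallskip
\emph{Step 3: $\mu_0\geq0$ on $R_1$.} Suppose that $\mu_0(x)<0$ for some $x\in R_1$. Consider the gauges $\mu$ such that $\mu(xg)=\mu_0(x)+\mu(g)$ for all $g$. This set contains $(\mu_0)_x$. It is stable under suprema of chains and under $\mu\mapsto\mu_h$. By Zorn's lemma it has a maximal element $\mu$. Then $\mu_h=\mu$ whenever $\mu(h)<\infty$, so $\mu(gh)=\mu(g)+\mu(h)$ for all $g,h$.

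The function $\mu$ is finite on non-zero elements. Indeed, suppose that $\mu(z)=\infty$ with $0\neq z\in R$. Lemma~\ref{l-test} gives $\psi_{1,e}(zz'\varpi^{-qa})=b\varpi^{-a}$ for all $a$. So $\mu(b)=\infty$ by \eqref{e-gauge}, which is impossible because $b$ divides $\varpi$.

Hence $\mu$ extends to $\cK$ and restricts to a valuation $v$ of $k(V)$. Let $-\delta<0$ be the minimum of $\mu$ on $R_1$, attained at $x'$. Then $x'$ does not vanish at the centre of $v$, and
\[
\mu(g)=v(g)-\delta\deg g.
\]
Given $0\neq g\in R[\varpi^{-1}]$ and $e$, we can find $h=\varpi^a(x')^j$, with $j\geq0$, such that $C_1<\mu(gh^q)\leq C_1+q\delta$. By \eqref{e-gauge} we have $\mu(\psi_{i,e}g)\geq-\mu(h)$, whence
\[
\mu(g)-q\mu(\psi_{i,e}g)\leq C_1+q\delta.
\]
The left side does not change when $g$ is multiplied by a $q$-th power, so the inequality holds for all non-zero $g\in\cK$. When $\psi_{i,e}g\neq0$, the left side equals $v(g)-qv(\psi_{i,e}g)+\delta l_e(n+1)$. So \eqref{e-aspsi} gives
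\[
a_s(v)\leq\delta.
\]

Let $j=\lceil\alpha d\rceil-1$. By Lemma~\ref{l-alpha}, every non-zero element of $(x')^{d-j}R_j$ has $v\leq\delta j/\alpha<\delta d$, and so has $\mu<0$. But $\mu\geq\mu_0\geq0$ on $S$. Therefore $\dim R_d/S_d\geq r_j$, contrary to \eqref{e-beta}.

\smallskip
\emph{Step 4: conclusion.} The space $R_j$ is spanned by monomials in a basis of $R_1$. So by Step 3, for each $\eta>0$ there is $C_\eta$ such that $\nu\geq-\eta j-C_\eta$ on $R_j$ for all $j$. Let $g\in R$, and apply Lemma~\ref{l-test} to $z=\varpi^a$ with $a=\lfloor(q-1)/(dH^n)\rfloor$. Then $bg=\psi_{1,e}(\varpi^az'g^q)$ and
\[
\nu(\varpi^az'g^q)\geq a-\eta(C+\deg g)q-C_\eta.
\]
For small $\eta$ this tends to infinity with $e$. Hence $bg\in S$ by \eqref{e-closed}.\qed

\section{Separation theorem}\label{s-sep}

We work in Set-up~\ref{setup}. Fix an admissible $m\geq1$ and sections $\sigma_i\in H^0(X,mL)$. For $y\in Y^\circ$ write $s_y=(\sigma_{i,y})_i$.

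\begin{theorem}[Separation theorem]\label{t-sep}
Suppose that the $\sigma_i$ form a basis of $H^0(X,mL)$. Then there are $w\geq1$ and an open set $U\subseteq Y^\circ$, containing all $m$-good points, such that:
\begin{enumerate}
\item[(a)] $s_y\neq0$ for all $y\in U$, and $|wmM|$ has no base point in $U$;
\item[(b)] if $y,y'\in U$ have the same image under $\phi_{|wmM|}$, there is an isomorphism $X_y\cong X_{y'}$ which takes $s_y$ to a scalar multiple of $s_{y'}$.
\end{enumerate}
\end{theorem}

\subsection{Operations in families}

Choose a very ample divisor $H$ on $X$ such that $R^if_*\cO_X(dH)=0$ for all $i,d\geq1$ and $\bigoplus_df_*\cO_X(dH)$ is generated in degree one. Over $Y_1$ the sheaves $\cR_d=f_*\cO_X(dH)$ are locally free, say of rank $r_d$, and commute with base change. For $y\in Y^\circ$, the fibre $R(y)$ of $\bigoplus\cR_d$ is the section ring of $(X_y,H)$. It is generated in degree one, with relations in degrees at most some $d_{\mathrm{rel}}$ independent of $y$. We write $H^n$ for the degree of a fibre, and we put $\cM=\cO_{Y_1}(mM)$.

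For a $k$-vector space $W$ let $W^{(q)}=W\otimes_{k,F^e}k$. Composing an operation with the bijection $R_d\to R_d^{(q)}$, $g\mapsto g\otimes1$, makes it $k$-multilinear.

\begin{lemma}\label{l-family}
Fix an operation of weight $j$, with inputs of degrees $d_1,\dots,d_a$ and output of degree $d$. There is a map of vector bundles on $Y_1$
\[
\cR_{d_1}\otimes\dots\otimes\cR_{d_a}\to F^{e*}\cR_d\otimes\cM^{j}
\]
whose fibre at each $y\in Y^\circ$ is this operation for $(X_y,H,s_y)$.
\end{lemma}

\begin{proof}
Let $X_1$ be the smooth locus of the variety $f^{-1}(Y_1)$, let $f_1\colon X_1\to Y_1$ be the induced map, and put $\omega=\omega_{X_1}\otimes f_1^*\omega_{Y_1}^{-1}$. By normality, $f_{1*}\cO(dH)=\cR_d$. The $\sigma_i$ are sections of $\omega^{-m}\otimes f_1^*\cM$. Through the natural map $\Omega^n_{X_1/Y_1}\to\omega$, relative Jacobians are sections of twists of $\omega$. This deals with (O1) and (O2).

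For (O3), let $\pi\colon X_1'\to X_1$ be the base change of the flat morphism $F^e\colon Y_1\to Y_1$. Let $\varphi\colon X_1\to X_1'$ be the relative Frobenius. Since $f_1$ is flat and Gorenstein, $\omega_{X_1'/Y_1}=\pi^*\omega$. Duality gives a trace $\varphi_*\omega\to\pi^*\omega$, and after twisting we get
\[
\varphi_*\big(\omega^{1-q}(qdH)\big)\to\pi^*\cO(dH).
\]
By flat base change, the direct image of the target on $Y_1$ is $F^{e*}\cR_d$. This defines the required map.

Where $f$ is smooth, the trace is the relative Cartier operator and commutes with base change (see \cite[Lemma 2.18]{PSZ}). This locus is dense in $X_y$ for $y\in Y^\circ$, so the fibre of our map at $y$ is as claimed.
\end{proof}

An operation has \emph{level at most $N$} if $e\leq N$ and its inputs and output have degree at most $N$. There are finitely many such operations. Put
\[
\bV_N=\bigoplus\Hom\big(k^{r_{d_1}}\otimes\dots\otimes k^{r_{d_a}},(k^{r_d})^{(q)}\big),\qquad G_N=\prod_{d=1}^N\GL_{r_d},
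\]
with one summand for each of them. Then $\bV_N$ is a rational representation of $G_N$. The weights of the operations define a non-negative grading on $k[\bV_N]$ and on $k[\bV_N]^{G_N}$.

Local frames of $\cM$ and of the $\cR_d$ turn the maps of Lemma~\ref{l-family} into a locally defined morphism $y\mapsto\xi_y$ from $Y_1$ to $\bV_N$. If $I$ is an invariant of weight $w$, the functions $I(\xi_y)$ glue to a section of $\cM^w$. As $Y\setminus Y_1$ has codimension at least two, we obtain a homomorphism of graded rings
\begin{equation}\label{e-inv}
k[\bV_N]^{G_N}\to\bigoplus_{w\geq0}H^0(Y,wmM).
\end{equation}

\subsection{Compatible filtrations}

Let $y\in Y^\circ$ and $R=R(y)$. We describe finite decreasing $\bZ$-filtrations of $R_1,\dots,R_N$ by their order function $\chi$, so that the steps are the subspaces $\{\chi\geq a\}$. We call $\chi$ \emph{$N$-compatible} if every operation $\mathrm{op}$ of level at most $N$ satisfies
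\[
q\,\chi(\mathrm{op}(g_1,\dots,g_a))\geq\chi(g_1)+\dots+\chi(g_a).
\]
In that case, for each $\lambda\in\bR$, the subspaces
\[
S^\lambda_d\coloneqq\{g\in R_d:\chi(g)\geq\lambda d\}
\]
are stable under these operations. Fix $\gamma>0$ with $r_d-r_{d-m(n+1)}\leq\gamma d^{n-1}$ for all $d\geq1$.

\begin{proposition}\label{p-rigid}
For every $N_1$ there are $N\geq N_1$ and an open set $U\subseteq Y^\circ$, containing all $m$-good points, with the following property. For every $y\in U$ and every $N$-compatible filtration on $R=R(y)$, there is $\lambda$ such that
\[
\chi\leq\lambda d\ \text{ on }R_d\setminus\{0\}\qquad\text{and}\qquad\dim R_d/S_d^\lambda\leq\gamma d^{n-1}\qquad(1\leq d\leq N_1).
\]
\end{proposition}

\begin{proof}
The property persists when $N$ increases, and $Y^\circ$ is Noetherian. So it is enough to work near one $m$-good point $y_0$. Let $\beta$ and $d_0$ be given by Theorem~\ref{t-gap} for $X_{y_0}$, and chosen as in \eqref{e-beta}. Pick $c>\max(d_0,N_1)$ so large that
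\begin{equation}\label{e-c}
r_d-r_{d-N_1}+\gamma d^{n-1}\leq\beta c^n\qquad\text{for }d=c,\ c+1.
\end{equation}
Call a family of subspaces $(S_d)$ \emph{large} if $S_c$ and $S_{c+1}$ have codimension at most $\beta c^n$. Call it \emph{very large} if $S_d$ has codimension at most $\gamma d^{n-1}$ for all $d\leq c+1$. By Theorem~\ref{t-gap}, a large closed family in $R(y_0)$ is very large.

Let $\cG_N\to Y^\circ$ be the product of the Grassmannian bundles of $\cR_1,\dots,\cR_N$, with all ranks allowed. By Lemma~\ref{l-family}, the families stable under the operations of level at most $N$ form a closed subset $Z_N\subseteq\cG_N$. For fixed $j$, the images of the $Z_N$ in $\cG_j$ are closed by properness, and they decrease with $N$. So they are eventually equal to some $Z_j^\infty$. The maps $Z^\infty_{j+1}\to Z_j^\infty$ are surjective. Hence every point of $Z_j^\infty$ extends to a closed family.

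The families that are large but not very large form a union of connected components of $\cG_{c+1}$. Its intersection with $Z^\infty_{c+1}$ is proper over $Y^\circ$ and has no point over $y_0$. So it has no point over a neighbourhood $U$ of $y_0$. Choose $N\geq c+1$ such that $Z_N$ maps onto $Z^\infty_{c+1}$.

Let $y\in U$ and let $\chi$ be $N$-compatible. The zero family is not large, by \eqref{e-beta}. So there is a greatest $\lambda$ for which $S^\lambda$ is large, and then $S^\lambda$ is very large. Suppose that $0\neq g\in R_j$ has $1\leq j\leq N_1$ and $\chi(g)>\lambda j$. Then for some $\lambda'>\lambda$ we have $gS^\lambda_{d-j}\subseteq S_d^{\lambda'}$ for $d=c,c+1$. Since $R$ is a domain, \eqref{e-c} shows that $S^{\lambda'}$ is large. This contradicts the choice of $\lambda$.
\end{proof}

\subsection{Proof of Theorem~\ref{t-sep}}

Choose positive integers $c_1,c_2,c_3$ and $N_1>c_3$, in this order, such that
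\begin{align}
r_{c_1}&>(1+r_1)\gamma(c_1+1)^{n-1},\label{e-c1}\\
r_{\lceil c_2/H^n\rceil-1}&>2\gamma(2c_2)^{n-1},\label{e-c2}\\
c_3&=(c_1+1)\max\{d_{\mathrm{rel}},\,2c_2,\,m(n+1)\},\notag\\
r_{N_1-c_3}&>2\gamma N_1^{n-1}.\label{e-N1}
\end{align}
Take $N$ and $U$ from Proposition~\ref{p-rigid}. The condition $s_y\neq0$ is open, as it amounts to the non-vanishing of an operation (O2) with inputs of degree one. So we may assume that it holds on $U$. Write $G=G_N$.

\smallskip
\emph{Step 1: the closed orbit.} Let $y\in U$ and $R=R(y)$. By Theorem~\ref{t-GIT}(ii), some one-parameter subgroup takes $\xi_y$ to a limit $\bar\xi_y$ with closed orbit. This subgroup splits each $R_d$ into weight spaces. It scales the component of an operation from weights $w_1,\dots,w_a$ to weight $w'$ by $t^{qw'-\sum w_i}$. Since the limit exists, the filtration by weights is $N$-compatible. The limit keeps exactly the components with $qw'=\sum w_i$.

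Let $\bar R$ denote $R_1\oplus\dots\oplus R_{N_1}$ with the limits of those operations (O1) and (O2) that stay in these degrees. Take $\lambda$ from Proposition~\ref{p-rigid}. For $d\leq N_1$, the space $S_d\coloneqq S_d^\lambda$ is the weight space of weight $\lambda d$, and all other weights of $R_d$ are smaller. Give $S$ the operations it inherits from $R$. By the description of the limit, the inclusion $S\to\bar R$ and the projection $\bar R\to S$ both commute with (O1) and (O2).

By \eqref{e-c1} there is a non-zero $z\in S_{c_1}$ with $zR_1\subseteq S_{c_1+1}$. For general $\mathbf x\in R_1^{n+1}$ and suitable $i$ we have $\sigma_{i,y}\Jac(z\mathbf x)^m\neq0$. Thus $\bar\xi_y$ has a non-zero component of type (O2).

\smallskip
\emph{Step 2: proof of (a).} Let $\xi^0$ be the projection of $\xi_y$ to the summands of weight zero. Suppose that all invariants of positive weight vanish at $\xi_y$. Then all invariants agree on $\xi_y$ and $\xi^0$, so $\bar\xi_y$ lies in the closure of $G\xi^0$. This contradicts Step 1.

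Choose homogeneous generators of $k[\bV_N]^G$. Let $w$ be a common multiple of their positive weights, such that the monomials of weight $w$ in the generators of positive weight embed the corresponding weighted projective space. By \eqref{e-inv}, $|wmM|$ has no base point in $U$.

\smallskip
\emph{Step 3: comparing two fibres.} Let $y,y'\in U$ have the same image under $\phi_{|wmM|}$. After rescaling the trivialisation of $\cM$ at $y'$, the generators of positive weight agree on $\xi_y$ and $\xi_{y'}$. So do those of weight zero, because they define regular functions on the projective variety $Y$. By Theorem~\ref{t-GIT}(i), $\bar\xi_y$ and $\bar\xi_{y'}$ lie in one orbit.

We use primes for the objects of Step 1 attached to $y'$. In degrees at most $N_1$ we obtain a graded linear map
\[
\rho\colon S'\hookrightarrow\bar R'\cong\bar R\twoheadrightarrow S\subseteq R,
\]
which commutes with (O1) and (O2). Its kernel in degree $N_1$ has dimension at most $\gamma N_1^{n-1}$.

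The map $\rho$ is injective in degrees at most $c_3$. Indeed, if it killed some non-zero $g\in S'_j$ with $j\leq c_3$, it would kill $gS'_{N_1-j}$. By \eqref{e-N1}, this space has dimension greater than $\gamma N_1^{n-1}$.

Choose a non-zero $z\in S'_{c_1}$ with $zR'_1\subseteq S'$. For $1\leq j\leq c_3/(c_1+1)$ define
\[
\tilde\rho(g)\coloneqq\rho(z^jg)/\rho(z)^j\qquad(g\in R'_j).
\]
This is a rational section of $jH$ on $X_y$. In this range of degrees, $\tilde\rho$ is linear, injective and multiplicative, and it agrees with $\rho$ on $S'$.

\smallskip
\emph{Step 4: $\tilde\rho(R_1')\subseteq R_1$.} Otherwise, as $X_y$ is normal, there is $x\in R'_1$ such that $\tilde\rho(x)$ has a pole along a prime divisor $E\subset X_y$. The subspace
\[
W=\{g\in S'_{c_2}:x^{c_2}g\in S'_{2c_2}\}
\]
has codimension at most $2\gamma(2c_2)^{n-1}$ in $R'_{c_2}$, and so does $\rho(W)$ in $R_{c_2}$. For $g\in W$, the section $\tilde\rho(x)^{c_2}\rho(g)=\rho(x^{c_2}g)$ is regular. So $\ord_E\rho(g)\geq c_2$.

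On the other hand, let $j=\lceil c_2/H^n\rceil-1$ and let $x_0\in R_1$ not vanish along $E$. Comparing degrees of divisors, a non-zero element of $x_0^{c_2-j}R_j$ has order at most $jH^n<c_2$ along $E$. Hence $\rho(W)$ has codimension at least $r_j$, contrary to \eqref{e-c2}.

\smallskip
\emph{Step 5: proof of (b).} The injection $\tilde\rho\colon R'_1\to R_1$ is a bijection, and it respects the relations of $R'$. So it extends to a surjection of graded rings $R'\to R$. This is an isomorphism because the Hilbert functions agree. We use it to identify $(X_{y'},H)$ with $(X_y,H)$, so that $\tilde\rho$ becomes the identity.

Let $\mathbf x\in R_1^{n+1}$ be general. Since $\rho$ commutes with (O2) on the inputs $z\mathbf x$, we get
\[
\rho(z)^{m(n+1)}\sigma_{i,y'}\Jac(\mathbf x)^m=\rho\big(\sigma_{i,y'}\Jac(z\mathbf x)^m\big)=\sigma_{i,y}\Jac(\rho(z)\mathbf x)^m.
\]
The right side equals $\rho(z)^{m(n+1)}\sigma_{i,y}\Jac(\mathbf x)^m$. Hence $\sigma_{i,y'}=\sigma_{i,y}$ for all $i$.\qed

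\section{Proof of the main theorem}

\begin{lemma}\label{l-count}
In Set-up~\ref{setup}, let $m$ be admissible and suppose that the image of $\phi=\phi_{|mL|}$ has dimension $\kappa(X,L)\geq0$. Let $g\colon U\to Z$ be a dominant morphism from a dense open subset of $Y^\circ$ to a variety. Assume that, for $y\in U$, the closure of $\phi(X_y)$ is defined and depends only on $g(y)$. Then $\kappa(X,L)\leq\kappa_f(L)+\dim Z$.
\end{lemma}

\begin{proof}
The image of the rational map $(g\circ f,\phi)$ contains a dense open subset $\Gamma$ of its closure, and $\kappa(X,L)\leq\dim\Gamma$. For general $y$, the fibre of $\Gamma\to Z$ over $g(y)$ has dimension $\dim\Gamma-\dim Z$. By assumption it lies in the closure of $\phi(X_y)$.
\end{proof}

\begin{theorem}\label{t-main}
In Set-up~\ref{setup}, assume that $Y$ has a good point $y_0$. Then, for general $y$,
\[
\kappa(X,L)\leq\kappa_f(L)+\kappa(Y,-K_Y-D)\leq\kappa(X_y,L_y)+\kappa(Y,-K_Y-D).
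\]
If $\kappa(Y,-K_Y-D)=0$, then $\kappa(X,L)=\kappa_f(L)$. Moreover, there are $l\geq1$ and a neighbourhood $U$ of $y_0$ such that $|-l(K_Y+D)|$ has no base point in $U$, and such that points of $U$ with the same image under this series have isomorphic fibres.
\end{theorem}

\begin{proof}
Choose $m$ so divisible that $y_0$ is $m$-good and the image of $\phi_{|mL|}$ has dimension $\kappa(X,L)$. Take $w$ and $U$ from Theorem~\ref{t-sep}, and put $l=wm$. This proves the last assertion.

The restriction of $\phi_{|mL|}$ to $X_y$ is given by $s_y$. By Theorem~\ref{t-sep}(b), the closure of its image depends only on $\phi_{|lM|}(y)$. The image of $\phi_{|lM|}$ has dimension at most $\kappa(Y,M)$. The remaining assertions follow from Lemma~\ref{l-count} and \eqref{e-kappaf}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-intro} and Corollary~\ref{c-semiample}]
Take $B=0$ and $D=0$. The point $y_0$ is good by Lemma~\ref{l-criteria}(i), so Theorem~\ref{t-main} applies. The case of equality follows from the remark after \eqref{e-kappaf}. In the corollary the threshold is infinite on every fibre, so $\bB(-K_Y)=\emptyset$.
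\end{proof}

\begin{remark}
The inequality of Theorem~\ref{t-main} also holds if the hypothesis is imposed on the geometric generic fibre. Indeed, this fibre becomes a closed fibre after extending $k$ to an algebraic closure of $k(Y)$, and the Iitaka dimensions do not change.
\end{remark}

\subsection{\texorpdfstring{$F$}{F}-pure fibres}

The fibres in \cite[Theorem 7.2]{BBC} are $F$-pure but need not be klt. For such fibres the invariant theory is much simpler.

In Set-up~\ref{setup}, let $y\in Y^\circ$ and suppose that $q-1\geq1$ is admissible. We say that a subspace $W\subseteq H^0(X,(q-1)L)$ is \emph{$F$-pure at $y$} if the maps $\Tr^e(\sigma_y\,\cdot\,)\colon F^e_*\cO_{X_y}\to\cO_{X_y}$, for $\sigma\in W$, are jointly surjective as maps of sheaves.

\begin{theorem}\label{t-Fpure}
In Set-up~\ref{setup}, assume the following for general $y$. For every admissible $m\geq0$ and every $\sigma\in H^0(X,mL)$ with $\sigma_y\neq0$, there is an admissible $q-1>m$ such that $\sigma\cdot H^0(X,(q-1-m)L)$ is $F$-pure at $y$. Then
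\[
\kappa(X,L)\leq\kappa_f(L)+\kappa(Y,-K_Y-D),
\]
with equality if $\kappa(Y,-K_Y-D)=0$.
\end{theorem}

\begin{proof}
We first prove a claim. \emph{If $W$ is $F$-pure at $y$, then some positive multiple of $M$ has a section which does not vanish at $y$, and which vanishes at every $y'\in Y^\circ$ where $W$ restricts to zero.}

Use the notation of Section~\ref{s-sep}, with index $q-1$ and a basis $\sigma_1,\dots,\sigma_a$ of $W$. By Serre vanishing there is $d$ such that the maps $\Tr^e(\sigma_{i,y}\,\cdot\,)\colon R_{qd}\to R_d$ are jointly surjective. Composing with the surjection $R_d^{\otimes q}\to R_{qd}$ gives a jointly surjective tuple
\[
\xi\in\Hom\big(R_d^{\otimes q},R_d^{(q)}\big)^{\oplus a}.
\]
Suppose that a one-parameter subgroup of $\GL(R_d)$ takes $\xi$ to $0$. Then every non-zero component of $\xi$, from weights $w_1,\dots,w_q$ to weight $w'$, has $qw'>\sum w_i$. So $w'$ is never the lowest weight, which contradicts surjectivity. By Theorem~\ref{t-GIT}, some homogeneous invariant of positive degree does not vanish at $\xi$. As in \eqref{e-inv}, it gives the required section.

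The hypothesis for $m=0$ shows that $\kappa(X,L)\geq0$ and, by the claim, that $|l_0M|\neq\emptyset$ for some $l_0\geq1$. Choose an admissible $m$ such that the image of $\phi=\phi_{|mL|}$ has dimension $\kappa(X,L)$. Let $U\subseteq Y^\circ$ be a dense open set on which the hypothesis holds, $|l_0M|$ is free, and $H^0(X,mL)$ restricts non-trivially to every fibre.

Consider the closed subsets of $U\times U$ defined by $\phi_{|lM|}(y)=\phi_{|lM|}(y')$, for $l=j!\,l_0$. They decrease with $j$, so they stabilise at some $l$. If $(y,y')$ lies in the stable set, then a section of any multiple of $M$ vanishes at $y$ if and only if it vanishes at $y'$.

For such a pair, suppose that $\phi(X_y)$ is not contained in the closure of $\phi(X_{y'})$. A homogeneous polynomial then gives a section $\sigma$ of a multiple of $mL$ with $\sigma_y\neq0$ and $\sigma_{y'}=0$. The hypothesis and the claim produce a section that vanishes at $y'$ but not at $y$, a contradiction. By symmetry the two closures agree. We conclude by Lemma~\ref{l-count} and \eqref{e-kappaf}.
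\end{proof}

\begin{remark}\label{r-Q0}
The condition $Q^0_y(X,B+f^*D)=k(y)$ of \cite{BBC} provides, for each $\sigma$ as above, arbitrarily large $q$ and a section $\sigma'\in H^0(X,(q-1-m)L)$ with $\Tr^e((\sigma\sigma')_y)=1$. So it implies the hypothesis of Theorem~\ref{t-Fpure}. That theorem replaces this global splitting by a local one and drops the assumption on the base locus.
\end{remark}

\section{Comparison with characteristic zero}

In \cite[Conjecture 1.5]{BBC} it is conjectured that a fibration as in Theorem~\ref{t-BBC0}, for which $\bB(-K_X)$ does not dominate $Y$, satisfies the condition on $Q^0_y$ modulo infinitely many primes. We do not prove this conjecture. However, the inequality itself holds for almost all reductions, whatever the base locus.

\begin{corollary}
Let $f\colon X\to Y$ be as in Theorem~\ref{t-BBC0}. Then $f$ has a model over a finitely generated subring $\Lambda\subset\bC$ such that, for every closed point of $\Spec\Lambda$, the geometric reduction of $f$ satisfies the hypothesis of Theorem~\ref{t-main}, with $B=0$ and $D=0$. In particular it satisfies \eqref{e-main}.
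\end{corollary}

\begin{proof}
Choose a general point $y_0$, an integer $m$ with $m\cdot\lct(X_{y_0};\mathfrak b_m)>1$, a basis of $H^0(X,-mK_X)$ and a log resolution of $\mathfrak b_m$. Spread out these data. After inverting an element of $\Lambda$, each reduction is a fibration of smooth varieties which is smooth over the reduction of $y_0$. Moreover, the log resolution reduces to a log resolution with the same coefficients. By Lemma~\ref{l-criteria}(ii), the reduction of $y_0$ is good.
\end{proof}

For pairs, the characteristic zero theorem \cite[Theorem 3.1]{BBC} assumes that the restricted system is klt. By Lemma~\ref{l-criteria}(ii), Theorem~\ref{t-main} gives the same statement in characteristic $p$ whenever that system has a log resolution. This is always the case for fibres of dimension at most three \cite{CP}. If every klt system is uniformly klt, the statement follows for all pairs.

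\subsection{An example}

Let $\Sigma_a\to\bP^1$ be the Hirzebruch surface with a section $C$ of self-intersection $-a\leq-3$. Let $E$ be a supersingular elliptic curve, and consider $f\colon X=\Sigma_a\times E\to\bP^1$. For sufficiently divisible $m$, the series $|-mK_X|$ is the sum of $m(1-2/a)\,(C\times E)$ and a free series. So the stable base locus dominates $\bP^1$, and no fibre is globally $F$-split. Both hypotheses of Theorem~\ref{t-BBCp} fail. The threshold on each fibre is $a/(a-2)$, so Theorem~\ref{t-intro} applies. As $a$ grows, this threshold tends to the critical value of Example~\ref{e-sharp}.

\end{document}
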